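\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\allowdisplaybreaks

\title[Monge--Amp\`ere equations with an isolated degeneracy]{Optimal regularity for Monge--Amp\`ere equations with an isolated degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that strictly convex solutions of
\[\det D^2u=|x|^\alpha,\qquad \alpha>0,\]
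are $C^{1,1}$ in every dimension. The same holds for right-hand sides that are comparable to $|x|^\alpha$ and satisfy a scale invariant H\"older condition. This regularity cannot be improved in general: for $n\geq5$ and $\alpha\geq13$ we construct a strictly convex solution in a domain of $\R^n$ that is not $C^2$. Hence the $C^{2,\delta}$ theorem of Daskalopoulos and Savin in the plane does not extend to all dimensions.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

This paper concerns the second derivatives of convex solutions of $\det D^2u=f$ near an interior point where $f$ vanishes. The model equation is
\begin{equation}\label{model}
\det D^2u=|x|^\alpha\quad\text{in }\Omega\subset\R^n,\qquad\alpha>0.
\end{equation}
We begin with what is known for positive and for vanishing right-hand sides.

\smallskip
If $f$ is positive and H\"older continuous, strictly convex solutions have H\"older continuous second derivatives by Caffarelli \cite{C1}. If the measure $f\,dx$ is only doubling, as in \eqref{model}, they are $C^{1,\delta}$ for a small $\delta$ \cite{C2}.

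\smallskip
For $f\geq0$, Guan \cite{G} and Guan--Trudinger--Wang \cite{GTW} obtained global $C^{1,1}$ estimates by the maximum principle. Their conditions require in particular that $f^{1/(n-1)}$ be Lipschitz, and examples of Wang \cite{W} show that the power $1/(n-1)$ cannot be increased in general. For \eqref{model} these results need $\alpha\geq n-1$. When $n\geq4$, they do not cover a smooth $f$ with a single nondegenerate zero.

\smallskip
More is known when $f$ behaves like a power of the distance to $\p\Omega$, because boundary localization theorems then describe the sections of $u$. See Savin \cite{S2} and Le--Savin \cite{LS1} for positive powers, and Le--Savin \cite{LS2} for negative powers.

\smallskip
In the plane, \eqref{model} was analyzed by Daskalopoulos and Savin \cite{DS}. They proved that solutions are $C^{2,\delta}$. They also showed that a solution behaves at the origin either like $|x|^{2+\alpha/2}$ or like $x_1^2+|x_2|^{2+\alpha}$, and that the first behavior is unstable. Their arguments are two-dimensional. In higher dimensions, Rios--Sawyer--Wheeden \cite{RSW} proved smoothness for certain smooth $f\sim|x|^{2k}$, assuming that $u$ is $C^2$ and that $D^2u$ has $n-1$ positive eigenvalues. Monotonicity formulas were recently found by Collins--Tong \cite{CT} for homogeneous densities, and by Jin--Mooney--Sen--Tu--Xiong \cite{JMSTX} for the different equation $\det D^2u=u^q$, whose isolated zeros they describe. To our knowledge, it has remained open for $n\geq3$ whether strictly convex solutions of \eqref{model} have bounded second derivatives for all $\alpha>0$, and whether they are always $C^2$.

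\smallskip
The answer to the first question is yes.

\begin{thm}[Interior $C^{1,1}$ estimates]\label{main1}
Let $\Omega\subset\R^n$ ($n\geq2$) be a bounded convex domain. Let $\alpha>0$, $0<\lambda\leq\Lambda$, and $\gamma\in(0,1)$ with $\gamma\leq\alpha$. Assume that, for all $x,\tilde x\in\Omega$,
\begin{gather}
\lambda|x|^\alpha\leq f(x)\leq\Lambda|x|^\alpha,\label{H1}\\
|f(x)-f(\tilde x)|\leq\Lambda|x-\tilde x|^\gamma(|x|+|\tilde x|)^{\alpha-\gamma}.\label{H2}
\end{gather}
Let $u\in C(\overline\Omega)$ be the convex Aleksandrov solution of $\det D^2u=f$ in $\Omega$ with $u=0$ on $\p\Omega$. Then, for each $\Omega'\Subset\Omega$,
\[\|D^2u\|_{L^\infty(\Omega')}\leq C(n,\alpha,\gamma,\lambda,\Lambda,\Omega,\Omega').\]
\end{thm}

Applied in small sections, the theorem shows that every strictly convex solution is locally $C^{1,1}$, whatever its boundary values. For $n\geq3$, Pogorelov's example shows that strict convexity is needed even where $f>0$. The hypotheses hold for $f=g|x|^\alpha$ with $g$ positive and H\"older continuous on $\overline\Omega$. They also hold near any zero of a smooth $f$ at which the first nonzero Taylor polynomial is positive definite.

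\smallskip
The answer to the second question is no.

\begin{thm}[Failure of $C^2$ regularity]\label{main2}
Let $n\geq5$ and $\alpha\geq13$. There is a bounded convex domain $\Omega\subset\R^n$ containing the origin such that the convex solution of \eqref{model} with $u=0$ on $\p\Omega$ is not $C^2$ in any neighborhood of the origin.
\end{thm}

This solution is strictly convex, smooth away from the origin, and $C^{1,1}$. For $\alpha=14$ the right-hand side is a polynomial. We do not decide whether $C^2$ regularity holds for $n=3,4$, or for small $\alpha$.

\smallskip
Parts of our proofs resemble those of Le--Savin \cite{LS2}: we control the sections at and near the degenerate set, rescale them, apply interior estimates, and combine the results over dyadic heights.

For Theorem \ref{main1} we have only one-sided control of the sections. A section of height $s^2$ reaches points at distance much larger than $s$ from the origin, so on such a section $f$ is almost invariant under translations of length $s$ (Proposition \ref{size}). Second difference quotients with step $s$ are therefore almost subsolutions of the linearized equation. We show that halving the step increases their supremum at most by a factor $1+Cs^\sigma$. The measure estimate in this argument is modeled on Caffarelli--Guti\'errez \cite{CG}.

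For Theorem \ref{main2} we prove a localization theorem at the origin for a class of symmetric solutions (Theorem \ref{loc}), by an improvement of flatness in the spirit of \cite{S1}. These solutions look like $|y|^2+|w|^{2+\alpha/2}$ with $(y,w)\in\R^{n-2}\times\R^2$. If $D^2u$ were continuous, the sections centered at nearby points of the $y_1$-axis would have the same shape (Proposition \ref{shape}). The symmetry is chosen so that the planar instability of \cite{DS} is suppressed at the origin but not at these points, and this gives a contradiction.

\smallskip
Section \ref{Sect2} contains the facts about sections that we use. Theorem \ref{main1} is proved in Section \ref{Sect3}. The localization theorem occupies Section \ref{Sect4}, and Theorem \ref{main2} is proved in Section \ref{Sect5}.

\section{Geometry of sections}\label{Sect2}

All solutions are convex and are understood in the Aleksandrov sense. We use freely the solvability of the Dirichlet problem, the comparison principle, and the stability of solutions under uniform limits; see \cite{Gu}. The section of $u$ at $x_0$ of height $h$ is
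\[S_u(x_0,h):=\{x\in\Omega:\ u(x)<u(x_0)+Du(x_0)\cdot(x-x_0)+h\}.\]
We write $a\sim b$ when $a/b$ lies between two positive constants.

\subsection{Known estimates}
A measure $\mu$ on $\Omega$ is \emph{doubling} if $\mu(S)\leq C_\mu\,\mu(S')$ for every convex $S\subset\Omega$, where $S'$ is the dilation of $S$ by the factor $1/2$ about its center of mass. The following is due to Caffarelli \cite{C2}; see also \cite{Gu}.

\begin{lem}[Sections for doubling measures]\label{doub}
Let $\Omega$ be bounded and convex, and let $\mu\neq0$ be finite and doubling. Let $\det D^2u=\mu$ in $\Omega$, with $u$ constant on $\p\Omega$. Then $u$ is strictly convex and $C^1$ in $\Omega$, and the following hold.
\begin{enumerate}
\item[(i)] If $S=S_u(x_0,h)\Subset\Omega$, then $|S|\,\mu(S)\sim h^n$ and $x_0-S\subset C(S-x_0)$, with constants depending only on $n$ and $C_\mu$.
\item[(ii)] If $x_0\in\Omega'\Subset\Omega$ and $h\leq h_0$, then $S_u(x_0,h)\subset B_{Ch^\eta}(x_0)\Subset\Omega$. The positive constants $h_0,\eta,C$ depend only on $n$, $C_\mu$, $\Omega$, $\Omega'$, and upper and lower bounds for $\mu(\Omega)$.
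\end{enumerate}
\end{lem}

By \cite{C1}, a strictly convex solution is $C^2$ wherever $f$ is positive and H\"older continuous. The estimates of \cite{C1}, applied in small sections, also give the next statement.

\begin{lem}[Convergence of Hessians]\label{conv}
Let $U$ be smooth with $D^2U>0$ in an open set $O$. If convex functions $v_k$ converge locally uniformly to $U$ in $O$, and $\det D^2v_k\to\det D^2U$ in $C^1_{loc}(O)$, then $v_k\to U$ in $C^{2,1/2}_{loc}(O)$.
\end{lem}

We also need the Aleksandrov--Bakelman--Pucci estimate, in the affine invariant form that follows from John's lemma. If $S$ is bounded, open and convex, $\psi\in C^2(S)\cap C(\overline S)$, and $\psi\geq0$ on $\p S$, then
\begin{equation}\label{ABP}
(\max\psi^-)^n\leq C(n)|S|\int_{\{\psi<0,\ D^2\psi\geq0\}}\det D^2\psi\,dx.
\end{equation}

\subsection{Size of sections}
Let $\e\in[0,1]$, and suppose that
\begin{equation}\label{H1e}
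\lambda(|x|+\e)^\alpha\leq f\leq\Lambda(|x|+\e)^\alpha\quad\text{in }\Omega.
\end{equation}
Set $\mu=f\,dx$, $d(S)=\e+\sup_S|x|$, and
\[\kappa:=\frac{\gamma\alpha}{2n+\alpha}.\]

\begin{prop}[Size of sections]\label{size}
Under \eqref{H1e}, the measure $\mu$ is doubling. Let $\det D^2u=f$ in $\Omega$, with $u$ constant on $\p\Omega$, and let $S=S_u(x_0,h)\Subset\Omega$. Then
\begin{equation}\label{vol}
\mu(S)\sim|S|\,d(S)^\alpha,\qquad|S|^2d(S)^\alpha\sim h^n.
\end{equation}
If $f$ also satisfies \eqref{H2}, and $0<s\leq\min\{1,h^{1/2}\}$, then
\begin{equation}\label{trans}
|f(\tilde x)-f(x)|\leq Cs^\kappa\,\frac{\mu(S)}{|S|}\qquad\text{for }x\in S,\ \tilde x\in\Omega,\ |\tilde x-x|\leq s.
\end{equation}
All constants depend only on $n,\alpha,\gamma,\lambda,\Lambda$.
\end{prop}

\begin{proof}
Let $S\subset\Omega$ be any convex open set, and let $x^*$ maximize $|x|$ in $\overline S$. On $x^*+\frac14(S-x^*)$ we have $|x|\geq|x^*|/2$. This proves the first relation in \eqref{vol} for all such $S$. Since $d(S)\leq3d(S')$, the measure is doubling. The second relation now follows from Lemma \ref{doub}(i).

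As $S\subset B_{d(S)}(0)$, we get $h^n\leq Cd(S)^{2n+\alpha}$. Hence $s/d(S)\leq Cs^{\alpha/(2n+\alpha)}\leq C$. By \eqref{H2}, the left-hand side of \eqref{trans} is at most $C(s/d(S))^\gamma d(S)^\alpha$, and \eqref{trans} follows.
\end{proof}

\section{Second derivative estimates}\label{Sect3}

Here we prove Theorem \ref{main1}. Replace $f$ by $f+\e^\alpha$ with $\e\in(0,1]$. Then \eqref{H2} and \eqref{H1e} hold, after a change of $\lambda$ and $\Lambda$ that does not depend on $\e$. The corresponding solutions are $C^2$ in $\Omega$, and they converge to the original solution as $\e\to0$. So we may assume that $u\in C^2(\Omega)$, provided that our bounds do not depend on $\e$.

Fix $\Omega'\Subset\Omega''\Subset\Omega$. In this section a constant is \emph{universal} if it depends only on $n,\alpha,\gamma,\lambda,\Lambda$ and these three domains. Fix a unit vector $e$, and let
\[Q_s(x):=s^{-2}\,[u(x+se)+u(x-se)-2u(x)].\]
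Since $u$ is convex and universally bounded, $0\leq Q_s\leq C_0/s$ in $\Omega''$ for small $s$, with $C_0\geq1$ universal. Moreover,
\begin{equation}\label{half}
4Q_{2s}(x)=Q_s(x+se)+2Q_s(x)+Q_s(x-se),
\end{equation}
so that $Q_s\leq2Q_{2s}$. The main point is to replace this factor $2$ by a factor close to $1$.

\begin{lem}[Halving the step]\label{key}
There are universal constants $\sigma,s_0,C>0$ with the following property. If $x_0\in\Omega''$, $s\leq s_0$, $1\leq M\leq C_0/s$, and $Q_{2s}\leq M$ in $B_{s^\sigma}(x_0)$, then
\[Q_s(x_0)\leq(1+Cs^\sigma)M.\]
\end{lem}

\begin{proof}
Subtract an affine function so that $u(x_0)=0$ and $u\geq0$. Put
\[S_t=\{u<t\},\qquad K=s^{-\kappa/(2n)},\qquad h=KMs^2,\qquad q=Q_s/M.\]
Then $h\leq C_0s^{1/2}$. By Lemma \ref{doub}(ii), $S_{16h}\Subset B_{s^\sigma}(x_0)$ if $\sigma<\eta/2$ and $s_0$ is small. Thus $0\leq q\leq2$ in $S_{16h}$. Since $u\geq0$, this gives $u(x\pm se)\leq2u(x)+2Ms^2$ there. By convexity,
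\begin{equation}\label{shift}
x+\tau e\in S_{4t}\qquad\text{if }x\in S_t,\quad|\tau|\leq s,\quad Ms^2\leq t\leq4h.
\end{equation}
Also $S_{16h}-x_0\subset16(S_h-x_0)$. Hence the quantities $|S_t|$, $d(S_t)$ and $\mu(S_t)$ change by at most universal factors for $h\leq t\leq16h$.

\smallskip\noindent
{\bf Step 1.} The function $q$ is almost a subsolution.

Let $(u^{ij})=(D^2u)^{-1}$ and $L=u^{ij}\p_{ij}$. We have $Lu=n$. The arithmetic-geometric mean inequality gives $L[u(\cdot\pm se)]\geq n\,(f(\cdot\pm se)/f)^{1/n}$. Since $a^{1/n}-1\geq-(1-a)^+$ for $a\geq0$, we find
\[Lq\geq-F,\qquad F:=\frac n{Ms^2}\sum_\pm\Big(1-\frac{f(\cdot\pm se)}f\Big)^+.\]
Each term of the sum is at most $1$, and $s^\kappa=K^{-2n}$. Therefore \eqref{trans} yields
\begin{equation}\label{Fest}
\int_{S_t}F^k\,d\mu\leq C(Ms^2)^{-k}K^{-2n}\mu(S_t)\qquad\text{for }k=1,n\ \text{ and }\ Ms^2\leq t\leq16h.
\end{equation}

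\smallskip\noindent
{\bf Step 2.} We show that
\begin{equation}\label{qe}
\int_{S_{4h}}|\p_eq|\,d\mu\leq C(M/h)^{1/2}\mu(S_h).
\end{equation}
Write $|\nabla q|^2=u^{ij}q_iq_j$ and $v=8h-u$. The matrix $(fu^{ij})$ is the cofactor matrix of $D^2u$, so it is divergence free in the sense of distributions. Integration by parts in $S_{8h}$ gives $\int|\nabla v|^2d\mu=n\int v\,d\mu$, and
\[\int v^2L(q^2)\,d\mu=\int q^2L(v^2)\,d\mu=\int q^2\,(2|\nabla v|^2-2nv)\,d\mu\leq Ch\,\mu(S_h).\]
On the other hand, $L(q^2)\geq2|\nabla q|^2-4F$, and $h^2\int F\,d\mu\leq Ch\,\mu(S_h)$ by \eqref{Fest}. As $v\geq4h$ in $S_{4h}$, we obtain
\[\int_{S_{4h}}|\nabla q|^2\,d\mu\leq Ch^{-1}\mu(S_h).\]
Next, $Q_s(x)$ is an average of $u_{ee}(x+\tau e)$ over $|\tau|\leq s$, with an even weight. By \eqref{shift} and Fubini's theorem,
\[\int_{S_{4h}}u_{ee}\,d\mu\leq Cd(S_h)^\alpha\int_{S_{16h}}Q_s\,dx\leq CM\mu(S_h).\]
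Since $(\p_eq)^2\leq u_{ee}|\nabla q|^2$, the Cauchy--Schwarz inequality gives \eqref{qe}.

\smallskip\noindent
{\bf Step 3.} We show that
\begin{equation}\label{L1}
\int_{S_h}(q-1)^+\,d\mu\leq CK^{-1/2}\mu(S_h).
\end{equation}
By \eqref{half} and the bound $Q_{2s}\leq M$, we have in $S_h$
\[(q(x)-1)^+\leq\frac14\int_{-s}^s|\p_eq(x+\tau e)|\,d\tau.\]
Let $\underline f(x)=\min_{|\tau|\leq s}f(x+\tau e)$. Multiply the last inequality by $\underline f(x)$ and integrate over $S_h$. Using \eqref{shift} and \eqref{qe}, we get
\[\int_{S_h}(q-1)^+\underline f\,dx\leq Cs(M/h)^{1/2}\mu(S_h)=CK^{-1/2}\mu(S_h).\]
Finally, $(q-1)^+\leq1$, and $\int_{S_h}(f-\underline f)\,dx\leq CK^{-2n}\mu(S_h)$ by \eqref{trans}. This proves \eqref{L1}.

\smallskip\noindent
{\bf Step 4.} Let $m(t)=\sup_{S_t}(q-1)^+$. We show that
\begin{equation}\label{rec}
m(t/2)\leq\tfrac78\,m(t)+C(h/t)^nK^{-1/2}\qquad\text{for }Ms^2\leq t\leq h.
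\end{equation}
Write $m=m(t)$. We may assume that $m(t/2)>\frac78m$. Consider in $S_t$ the function
\[\psi=1+m-q+\frac m{2t}(u-t).\]
It is nonnegative on $\p S_t$, and it is less than $-m/8$ at some point of $S_{t/2}$. Where $\psi<0$, we have $q-1>m/2$. Where $D^2\psi\geq0$, we have
\[\det D^2\psi\leq f\,(L\psi/n)^n\leq f\,(F+m/t)^n.\]
Let $E=S_t\cap\{q-1>m/2\}$. By \eqref{ABP}, \eqref{Fest}, and $|S_t|\mu(S_t)\leq Ct^n$,
\[m^n\leq Cm^n\frac{\mu(E)}{\mu(S_t)}+CK^{-n}.\]
Hence either $m\leq CK^{-1}$, or $\mu(E)\geq c\mu(S_t)$. In the second case we use
\[\mu(S_t)\geq ct^n/|S_t|\geq ct^n/|S_h|\geq c(t/h)^n\mu(S_h)\]
and \eqref{L1} to obtain $m\leq C(h/t)^nK^{-1/2}$. In both cases \eqref{rec} follows, because $m(t/2)\leq m$.

\smallskip\noindent
{\bf Step 5.} Conclusion. Let $j$ be the largest integer with $2^{jn}\leq K^{1/4}$. Apply \eqref{rec} with $t=2^{-i}h$ for $0\leq i<j$, and recall that $m(h)\leq1$. We find
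\[q(x_0)-1\leq(7/8)^j+CK^{-1/4}.\]
The right-hand side is at most $Cs^\sigma$ if $\sigma$ is small and universal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $x_1\in\Omega'$, $s_j=2^{-j}s_0$, and $r_j=\sum_{i>j}s_i^\sigma$. Decrease $s_0$ universally so that $s_0\leq1$ and $B_{r_0}(x_1)\subset\Omega''$. Put
\[M_j=\max\Big\{1,\ \sup_{B_{r_j}(x_1)}Q_{s_j}\Big\}\leq C_0/s_j.\]
Lemma \ref{key}, with $s=s_{j+1}$ and $M=M_j$, applies at every point of $B_{r_{j+1}}(x_1)$. It gives $M_{j+1}\leq(1+Cs_{j+1}^\sigma)M_j$. The product of these factors converges, so
\[u_{ee}(x_1)=\lim_{j\to\infty}Q_{s_j}(x_1)\leq CM_0\leq C.\]
Since $e$ is arbitrary and $u$ is convex, the theorem follows.
\end{proof}

\section{A localization theorem for symmetric solutions}\label{Sect4}

From now on, $n\geq5$ and $\alpha\geq13$. Let $m=n-2$, and write
\[x=(y,w)\in\R^m\times\C,\qquad y=(y_1,z,\zeta)\in\R\times\C\times\R^{n-5},\qquad w=re^{i\theta}.\]
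In this section, the constants $c$ and $C$ depend only on $n$ and $\alpha$. Set
\[\beta=2+\frac\alpha2,\qquad c_0=\frac1{\beta\sqrt{\beta-1}},\qquad U(x)=\frac12|y|^2+c_0|w|^\beta,\]
so that $\det D^2U=|w|^\alpha$. Denote
\[\calE_h=\{U<h\},\qquad T_h(y,w)=(h^{1/2}y,\ h^{1/\beta}w).\]
Then $U\circ T_h=hU$.

Let $G_0$ be the group generated by the maps $(z,w)\mapsto(e^{2it}z,e^{it}w)$ with $t\in\R$, the map $(z,w)\mapsto(\bar z,\bar w)$, and the orthogonal maps of $\zeta$. Its set of fixed points is the $y_1$-axis. Taking $t=\pi$, we see that it contains the map $(y,w)\mapsto(y,-w)$. Let $G$ be generated by $G_0$ and $(y,w)\mapsto(-y,w)$.

Call an $m\times m$ matrix \emph{admissible} if it is diagonal and is a multiple of the identity on each of the blocks $y_1$, $z$, $\zeta$. These are exactly the matrices of the $G$-invariant quadratic forms in $y$. For admissible $B$ and $A$, with $A>0$, let
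\[f_B(x)=(|w|^2+|By|^2)^{\alpha/2},\qquad\hat A(y,w)=(Ay,\ (\det A)^{-1/\beta}w).\]
The maps $\hat A$ and $T_h$ commute with each other and with $G$. Since $4+\alpha=2\beta$, a direct computation shows that if $\det D^2v=f_B$, then
\begin{equation}\label{scale}
\det D^2\big(h^{-1}v\circ\hat AT_h\big)=f_{B'},\qquad B'=h^{\frac12-\frac1\beta}(\det A)^{\frac1\beta}BA.
\end{equation}

\begin{thm}[Localization at the origin]\label{loc}
There is $\e_0=\e_0(n,\alpha)>0$ such that the following holds. Let $B$ be admissible, and let $v\in C(\overline{\calE_1})$ be a $G$-invariant solution of $\det D^2v=f_B$, with
\[|v-U|\leq\e_0\ \text{ in }\calE_1,\qquad\|B\|\leq\e_0^n.\]
Then, for some admissible $A>0$,
\[v(\hat Ax)-v(0)=(1+o(1))\,U(x)\quad\text{as }x\to0.\]
\end{thm}

The proof rests on the linearized operator at $U$, which is defined for $w\neq0$ by
\[L_0\phi:=\tr\big((D^2U)^{-1}D^2\phi\big)=\Delta_y\phi+\frac{r^{2-\beta}}{c_0\beta}\Big(\frac{\phi_{rr}}{\beta-1}+\frac{\phi_r}r+\frac{\phi_{\theta\theta}}{r^2}\Big).\]
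The equation $L_0\phi=0$ is invariant under $T_h$ and under translations in $y$. We have $L_0(c_0r^\beta)=2$, and
\begin{equation}\label{modes}
L_0(r^ae^{il\theta})=0\quad\Longleftrightarrow\quad a(a+\beta-2)=(\beta-1)l^2.
\end{equation}
In particular, $r^{2-\beta}$ is a solution that blows up on $\{w=0\}$. By adding small multiples of it, we may disregard $\{w=0\}$ when we apply the maximum principle to bounded functions.

\begin{lem}[Expansion for the linearized equation]\label{lin}
Let $\phi$ be a $G$-invariant solution of $L_0\phi=0$ in $\calE_1\setminus\{w=0\}$, with $|\phi|\leq1$. Then $\phi$ extends continuously to $\calE_1$. There is an admissible matrix $H$, with $\|H\|\leq C$, such that
\[|\phi-\phi(0)-P_H|\leq CU^{1+\delta}\ \text{ in }\calE_{1/2},\qquad P_H:=y\cdot Hy-(\tr H)\,c_0|w|^\beta,\]
where $\delta=\delta(n,\alpha)>0$.
\end{lem}

\begin{proof}
{\bf Step 1.} H\"older estimates. Steps 1 and 2 do not use the symmetry.

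Let $\psi$ be a solution with $0\leq\psi\leq1$ in the connected set $\calE_1\setminus\{w=0\}$. Replacing $\psi$ by $1-\psi$ if necessary, we may assume that $\psi\geq1/2$ at a fixed point of this set. By the Harnack inequality, $\psi\geq c$ on $\{|y|\leq1,\ 4mc_0r^\beta=1\}$.

The function $b=\frac34-|y|^2+mc_0r^\beta$ solves $L_0b=0$. In the cylinder $\{|y|\leq1,\ 4mc_0r^\beta\leq1\}$ it satisfies $b\leq1$, with $b\leq0$ where $|y|=1$. Hence $\psi\geq cb$ in the cylinder, and so $\psi\geq c/2$ in $\calE_{1/(4m)}$.

Thus the oscillation of a bounded solution decreases by a fixed factor from $\calE_1$ to $\calE_{1/(4m)}$. By scaling and translation, $\phi$ extends continuously to $\{w=0\}$, and for some $\delta\in(0,1/2)$,
\begin{equation}\label{hold}
|\phi(y,w)-\phi(y_0,0)|\leq C\,U(y-y_0,w)^\delta
\end{equation}
on compact subsets of $\calE_1$, with $C$ depending also on the subset.

\smallskip\noindent
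{\bf Step 2.} Derivatives in $y$. On compact subsets we have
\[|\phi(y+k,w)-\phi(y,w)|\leq C|k|^{2\delta}.\]
For $|k|\geq r^{\beta/2}$ this follows from \eqref{hold}. For smaller $|k|$ it follows from \eqref{hold} and the interior gradient estimate, after rescaling by $T_h$ with $h=r^\beta$. Differences in $y$ of solutions are again solutions. The iteration with difference quotients in \cite[Section 5.3]{CC} therefore bounds each derivative $D_y^k\phi$ on compact subsets of $\calE_1$. These derivatives are bounded solutions, so they also satisfy \eqref{hold}.

\smallskip\noindent
{\bf Step 3.} The expansion. Let $H=\frac12D_y^2\phi(0)$, which is admissible by symmetry. Since $\phi$ is even in $y$, Step 2 gives
\[\phi(y,w)=\phi(0,w)+y\cdot Hy+O(|y|^2r^{\beta\delta}+|y|^4).\]
The function $\phi(0,w)=g(r)$ is radial and bounded. The equation at $y=0$ reads
\[\frac{r^{3-2\beta}(r^{\beta-1}g')'}{c_0\beta(\beta-1)}=-\Delta_y\phi(0,w)=-2\tr H+O(r^{\beta\delta}).\]
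We integrate twice. Boundedness excludes the term $r^{2-\beta}$, and so $g(r)=\phi(0)-(\tr H)c_0r^\beta+O(r^{\beta(1+\delta)})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
Fix a small $\tau=\tau(n,\alpha)>0$, to be specified below. We claim that the following holds for all small $\e$. If $v$ and $B$ satisfy the hypotheses with $\e$ in place of $\e_0$, then there is an admissible $A$ with $\|A-I\|\leq C\e$ such that
\begin{equation}\label{improve}
\big|\tau^{-1}[v(\hat AT_\tau x)-v(0)]-U(x)\big|\leq\e/2\quad\text{in }\calE_1.
\end{equation}
Suppose that the claim fails along a sequence $v_k$, $B_k$, with $\e_k\to0$.

\smallskip\noindent
{\bf Step 1.} Linearization. Let $\bar v_k$ solve $\det D^2\bar v_k=|w|^\alpha$ in the strictly convex domain $\calE_1$, with $\bar v_k=v_k$ on $\p\calE_1$. By uniqueness, $\bar v_k$ is $G$-invariant. We have $0\leq f_{B_k}-|w|^\alpha\leq C\e_k^{2n}$. Comparing $v_k$ with $\bar v_k$ and with $\bar v_k+C\e_k^2(|x|^2-C)$, we get
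\begin{equation}\label{vbar}
|v_k-\bar v_k|\leq C\e_k^2.
\end{equation}
Also by comparison, $\phi_k=(\bar v_k-U)/\e_k$ satisfies $|\phi_k|\leq1$.

By Lemma \ref{conv}, in $\calE_1\setminus\{w=0\}$ the functions $\phi_k$ solve linear equations whose coefficients converge to those of $L_0$ in $C^{1/2}_{loc}$. By Schauder estimates, a subsequence converges in $C^2_{loc}$ of this set to a function $\phi$ as in Lemma \ref{lin}.

\smallskip\noindent
{\bf Step 2.} We show that $\phi_k\to\phi$ uniformly in $\calE_{1/4}$, including near $\{w=0\}$.

Let $\omega\in(0,1)$. Choose $\rho>0$ so small that, for every $|y_0|\leq3/4$, the cylinder
\[\mathcal C=\{|y-y_0|<\rho,\ 3mc_0|w|^\beta<\omega\rho^2\}\]
lies in $\calE_{1/2}$, and the oscillation of $\phi$ in $\mathcal C$ is at most $\omega$. For $t=1\pm6\e_k/\rho^2$, the convex functions
\[U_k^\pm=U+\frac{t-1}2|y-y_0|^2+(t^{-m/2}-1)\,c_0|w|^\beta\]
solve $\det D^2U_k^\pm=|w|^\alpha$. Moreover,
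\[(U_k^\pm-U)/\e_k\to\pm b\ \text{ uniformly},\qquad b:=3\rho^{-2}\big(|y-y_0|^2-mc_0|w|^\beta\big).\]
We have $b\geq-\omega$ in $\mathcal C$, and $b\geq2$ where $|y-y_0|=\rho$. On the rest of $\p\mathcal C$, we know that $\phi_k\to\phi$ uniformly. Hence
\[|\phi_k-\phi(y_0,0)|\leq b+2\omega+o(1)\quad\text{on }\p\mathcal C.\]
Comparing $\bar v_k$ with $U_k^\pm$ plus constants, we obtain the same bound in $\mathcal C$. At $y=y_0$ we have $b\leq0$, so there $|\phi_k-\phi|\leq3\omega+o(1)$. This bound is uniform in $y_0$, and $\omega$ is arbitrary, which proves Step 2.

\smallskip\noindent
{\bf Step 3.} Proof of the claim. Let $H$ be given by Lemma \ref{lin}, and let $A_k=(I+\e_kH)^{-1}$. Then $U\circ\hat A_k^{-1}=U+\e_kP_H+O(\e_k^2)$. By \eqref{vbar}, Step 2 and Lemma \ref{lin},
\[|v_k-v_k(0)-U\circ\hat A_k^{-1}|\leq\e_k\big(C\tau^{1+\delta}+o(1)\big)\quad\text{in }\calE_{2\tau}.\]
If $\tau\leq1/8$ and $C\tau^\delta\leq1/4$, this gives \eqref{improve} for large $k$, a contradiction.

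\smallskip\noindent
{\bf Step 4.} Iteration. We require also that $2\tau^{\frac12-\frac1\beta}\leq2^{-n}$. By \eqref{scale}, the rescaled function in \eqref{improve} then satisfies the hypotheses with $\e/2$ in place of $\e$. Repeating the argument, we obtain admissible matrices $A^{(j)}$ that converge to some $A>0$, such that
\[\big|\tau^{-j}[v(\hat A^{(j)}T_{\tau^j}x)-v(0)]-U(x)\big|\leq2^{-j}\e_0\quad\text{in }\calE_1.\]
This gives $v(\hat Ax)-v(0)=U(x)+o(\tau^j)$ for $\tau^{j+1}\leq2U(x)\leq\tau^j$, as $j\to\infty$. The theorem follows.
\end{proof}

\section{A solution with discontinuous Hessian}\label{Sect5}

In this last section we prove Theorem \ref{main2}. For a function $v$, write
\[\check v(y_1,z,\zeta,w)=v(-y_1,z,\zeta,w).\]
If $v$ is $G$-invariant, so is $\check v$. We shall use the connected open cones
\[\calW_1=\{\re(\bar zw^2)>0\},\qquad\calW_2=\calW_1\cap\{y_1>0\}.\]

\subsection{Construction of the solution}
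Let $\chi(r)$ be smooth, zero for $r\leq1$, and positive for $r>1$. The function $\varphi=\chi(|w|)\,y_1\re(\bar zw^2)$ is $G$-invariant, and $\check\varphi=-\varphi$. For small $t>0$, the function $U+t\varphi$ is convex in $\calE_3$. Let $v$ solve
\[\det D^2v=f_{tI}\ \text{ in }\Omega_t:=\{x\in\calE_3:\ U+t\varphi<2\},\qquad v=2\ \text{ on }\p\Omega_t.\]
Then $v$ is $G$-invariant. It is strictly convex, and smooth away from the origin, since $f_{tI}\sim|x|^\alpha$. By comparison, $v\to U$ uniformly in $\calE_1$ as $t\to0$. We fix $t$ so small that Theorem \ref{loc} applies.

We claim that $v>\check v$ in $\Omega_t\cap\calW_2$. Since $\varphi\geq0$ in $\calW_2$, the function $\check v$ is defined in this set. On $\p\Omega_t\cap\calW_2$ we have $v\geq\check v$, with strict inequality at the points where $|w|>1$. Such points exist because $c_0<1$.

Next, $v=\check v$ on $\p\calW_2$. This is clear where $y_1=0$. Where $\re(\bar zw^2)=0$, we use that $\check v(y_1,z,\zeta,w)=v(y_1,-z,\zeta,w)$, and that $(z,w)$ and $(-z,w)$ lie in the same $G_0$-orbit. To see the latter, rotate so that $w$ is real and $z$ is imaginary, and then conjugate.

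Finally, $v$ and $\check v$ solve the same equation in the connected set $\Omega_t\cap\calW_2$. The strong maximum principle proves the claim.

Let $u=v\circ\hat A-v(0)$, with $A$ from Theorem \ref{loc}. Then $u$ is $G$-invariant, it is constant on the boundary of a bounded convex domain, and it solves $\det D^2u=f_B$ there with $B$ admissible and invertible. Moreover,
\begin{equation}\label{props}
u=(1+o(1))U\ \text{ as }x\to0,\qquad Z:=u-\check u>0\ \text{ in }\calW_2\text{ near }0.
\end{equation}
A constant multiple of $u(B^{-1}y,w)$ solves \eqref{model}. So it suffices to prove that $u$ is not $C^2$ near the origin. Constants may now depend on $u$.

\subsection{Sections near the origin}
For $s\geq0$, let $p_s$ be the point of the $y_1$-axis with $y_1=s$. Define
\[u_{s,h}(x)=h^{-1}\,[u(p_s+T_hx)-u(p_s)-Du(p_s)\cdot T_hx],\]
and define $\check u_{s,h}$ in the same way from $\check u$.

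\begin{prop}[Shape of sections centered on the axis]\label{shape}
Assume that $u$ is $C^2$ near the origin. If $h\to0$ and $sh^{-1/\beta}\to0$, then $u_{s,h}$ and $\check u_{s,h}$ converge to $U$, locally uniformly in $\R^n$ and in $C^2_{loc}(\{w\neq0\})$.
\end{prop}

\begin{proof}
We treat $u$; the proof for $\check u$ is the same. By \eqref{props}, $D^2_yu(0)=I$.

\smallskip\noindent
{\bf Step 1.} Compactness. The section $S=S_u(p_s,h)$ is $G_0$-invariant, and in particular it is symmetric under $w\mapsto-w$. So its projection to the $y$-space equals its slice by $\{w=0\}$. Since $D_y^2u$ is close to $I$ near the origin, this slice lies between two balls centered at $p_s$ with radii comparable to $h^{1/2}$.

The projection of $S$ to the $w$-plane is a disc, say of radius $\varrho$. By convexity, the fiber of $S$ over any $w$ with $|w|<\varrho/2$ contains a translate of the slice dilated by $1/2$. Therefore $|S|\sim h^{m/2}\varrho^2$. Now \eqref{vol} gives
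\[\varrho^4\,(s+h^{1/2}+\varrho)^\alpha\sim h^2.\]
As $s+h^{1/2}\leq h^{1/\beta}$ and $4+\alpha=2\beta$, we conclude that $\varrho\sim h^{1/\beta}$.

Thus $T_h^{-1}(S-p_s)$ lies in a fixed ball and has volume bounded below. By Lemma \ref{doub}(i), it contains a fixed ball $B_c(0)$. Applying this at the height $Kh$, for any fixed $K\geq1$, we see that $0\leq u_{s,h}\leq K$ in $T_KB_c(0)$. Hence the convex functions $u_{s,h}$ are locally uniformly bounded.

\smallskip\noindent
{\bf Step 2.} Identification of the limit. Let $W$ be a subsequential limit. It is convex and $G_0$-invariant, with $W\geq0=W(0)$. We have
\[\det D^2u_{s,h}=\big(|w|^2+h^{-2/\beta}|B(p_s+h^{1/2}y)|^2\big)^{\alpha/2}\to|w|^\alpha,\]
so $\det D^2W=|w|^\alpha$. Also $D_y^2u_{s,h}(x)=D^2_yu(p_s+T_hx)\to I$ locally uniformly. Hence
\[W=\tfrac12|y|^2+y\cdot b(w)+V(w)\]
for some functions $b$ and $V$.

Since $W$ is convex in $w$ for every $y\in\R^m$, the map $b$ is affine. It is even in $w$, hence constant, and $W\geq0=W(0)$ forces $b=0$. The function $V$ is radial, vanishes at $0$, and solves $\det D^2V=|w|^\alpha$ in $\R^2$. Therefore $V=c_0|w|^\beta$, that is, $W=U$. The $C^2$ convergence follows from Lemma \ref{conv}.
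\end{proof}

\subsection{Barriers}
Let $a$ be the positive root of $a(a+\beta-2)=4(\beta-1)$. We have
\begin{equation}\label{gap}
a<\frac\beta2-1.
\end{equation}
Indeed, \eqref{gap} is equivalent to $3\alpha^2>32\alpha+64$, which holds for $\alpha\geq13$. Set
\[\Psi_1=|w|^{a-2}\re(\bar zw^2),\qquad\Psi_2=y_1\Psi_1,\qquad\nu_1=\frac12+\frac a\beta,\qquad\nu_2=1+\frac a\beta.\]
By \eqref{modes}, $L_0\Psi_i=0$. Moreover $\Psi_i\circ T_h=h^{\nu_i}\Psi_i$, and $\Psi_i$ is positive in $\calW_i$ and vanishes continuously on $\p\calW_i$. Note that $\nu_1<1<\nu_2$. Thus, compared with $U$, the mode $\Psi_2$ decays at small scales, while $\Psi_1$ grows.

\begin{lem}[Strict subsolutions]\label{barrier}
Let $p>1$ and $i\in\{1,2\}$. For $\delta_i>0$, put
\[\Phi_i=\Psi_i^p-\delta_iU^{p\nu_i}\ \text{ in }\calW_i,\qquad\calK_i=\{x\in\calW_i:\ \Phi_i(x)\geq0\}.\]
For all sufficiently small $\delta_i$, the set $\calK_i\cap\{U=1\}$ is a compact subset of $\calW_i$ on which $L_0\Phi_i>0$, and $\Phi_i$ is positive somewhere on it.
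\end{lem}

\begin{proof}
Only the inequality $L_0\Phi_i>0$ needs proof. We work on $\calW_i\cap\{U=1\}$, and write $|\nabla\phi|_0^2=D\phi\cdot(D^2U)^{-1}D\phi$. Since $L_0U=n$ and $|\nabla U|_0^2\leq2U$, we have $|L_0U^{p\nu_i}|\leq C_1$. Hence
\[L_0\Phi_i\geq\Psi_i^pN_i-C_1\delta_i,\qquad N_i:=p(p-1)|\nabla\log\Psi_i|_0^2.\]
Write $\Psi_1=\xi r^a$, where $\xi=\re(\bar ze^{2i\theta})$. Keeping only the derivatives in $y$ and $r$, we get
\[N_1\geq c(\xi^{-2}+r^{-\beta}),\qquad N_2\geq c(\xi^{-2}+r^{-\beta}+y_1^{-2}).\]
So $N_i\geq c>0$, and $N_i\to\infty$ as $\Psi_i\to0$. Choose $c_1>0$ such that $N_i>C_1$ wherever $\Psi_i^p\leq c_1$. At such points of $\calK_i$ we have $\Psi_i^pN_i>C_1\delta_i$, because $\Psi_i^p\geq\delta_i$. At the other points $\Psi_i^pN_i\geq cc_1$, which exceeds $C_1\delta_i$ if $\delta_i$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that the function $u$ constructed above is $C^2$ near the origin. By \eqref{gap}, $1+\beta\nu_1<\beta$. We can therefore fix $p>1$ and $b\in(2,\beta)$ with
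\begin{equation}\label{pb}
p(1+b\nu_1)<b.
\end{equation}
Fix $\delta_1$ as in Lemma \ref{barrier}. The set
\[\Sigma=p_1+\big(\calK_1\cap\{U=1/8\}\big)\]
is a compact subset of $\calW_2$, since $y_1\geq1/2$ on it. Fix $\delta_2$ as in Lemma \ref{barrier}, so small that $\Phi_2>0$ on $\Sigma$.

\smallskip\noindent
{\bf Step 1.} The equation for $Z$. Since $u$ and $\check u$ solve the same equation, near the origin and for $x\neq0$ we have
\[\mathcal LZ=0,\qquad\mathcal L\phi:=\tr\Big(\int_0^1\big(tD^2u+(1-t)D^2\check u\big)^{-1}dt\ D^2\phi\Big).\]
Under the change of variables $x=p_s+T_h\xi$, the operator $h\mathcal L$ becomes the operator built in the same way from $u_{s,h}$ and $\check u_{s,h}$. By Proposition \ref{shape}, its coefficients converge to those of $L_0$, uniformly on $\calK_i\cap\{U=1\}$. We also have $\Phi_i\circ T_h=h^{p\nu_i}\Phi_i$. So Lemma \ref{barrier} provides $h_0>0$ such that
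\begin{equation}\label{sub}
\mathcal L[\Phi_i(\cdot-p_s)]>0\quad\text{on }p_s+\big(\calK_i\cap\{U=h\}\big),\qquad\text{if }h\leq h_0\text{ and }sh^{-1/\beta}\leq h_0.
\end{equation}
We take $h_0$ so small that $Z>0$ in $\calW_2\cap\overline{\calE_{h_0}}$.

\smallskip\noindent
{\bf Step 2.} A lower bound at the origin. By compactness, $Z\geq c\Phi_2$ on $\calK_2\cap\{U=h_0\}$ for some $c>0$. On the rest of the boundary of $\calK_2\cap\calE_{h_0}$, including the origin, we have $\Phi_2=0\leq Z$. By \eqref{sub} with $s=0$, the function $c\Phi_2-Z$ has no interior maximum. Hence $Z\geq c\Phi_2$ in $\calK_2\cap\calE_{h_0}$. In particular, for small $s>0$,
\begin{equation}\label{outer}
Z\geq cs^{2p\nu_2}\quad\text{on }T_{s^2}\Sigma=p_s+\big(\calK_1\cap\{U=s^2/8\}\big).
\end{equation}

\smallskip\noindent
{\bf Step 3.} A lower bound near $p_s$. Consider the region
\[\mathcal R=p_s+\big(\calK_1\cap\{s^b\leq U\leq s^2/8\}\big).\]
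It lies in $\calW_2$. Since $b<\beta$, inequality \eqref{sub} with $i=1$ holds throughout $\mathcal R$ when $s$ is small.

Let $\xi^*$ be a maximum point of $\Phi_1$ on $\calK_1\cap\{U=1\}$, and consider
\[c's^p\big(\Phi_1(\cdot-p_s)-\Phi_1(\xi^*)\,s^{bp\nu_1}\big).\]
This function is nonpositive on the inner and lateral parts of $\p\mathcal R$. On the outer part it is at most $Z$ if $c'>0$ is small and independent of $s$, by \eqref{outer} and the identity $2\nu_2=2\nu_1+1$. By the maximum principle, it is at most $Z$ in $\mathcal R$.

Take $h=2^{1/(p\nu_1)}s^b$. For small $s$, the point $p_s+T_h\xi^*$ belongs to $\mathcal R$, and we obtain
\begin{equation}\label{low}
Z(p_s+T_h\xi^*)\geq c\,s^{p(1+b\nu_1)}.
\end{equation}

\smallskip\noindent
{\bf Step 4.} Conclusion. The functions $u$ and $\check u$ agree on the $y_1$-axis. By $G_0$-invariance, their gradients at $p_s$ are parallel to this axis. Hence they have the same tangent plane at $p_s$, and Proposition \ref{shape} gives
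\[Z(p_s+T_h\xi^*)=h\,\big[u_{s,h}(\xi^*)-\check u_{s,h}(\xi^*)\big]=o(s^b)\quad\text{as }s\to0.\]
This is incompatible with \eqref{low} and \eqref{pb}. Therefore $u$ is not $C^2$ in any neighborhood of the origin.
\end{proof}

\begin{rem}
By \eqref{props}, $u=\frac12|y|^2+o(|x|^2)$ at the origin. So the example has a second order Taylor expansion at every point, and its Hessian is locally bounded by Theorem \ref{main1}. Only the continuity of the Hessian at the origin fails.
\end{rem}

\end{document}
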